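\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm,tikz}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\x}{\bm{x}}
\newcommand{\y}{\bm{y}}
\newcommand{\ba}{\bm{\alpha}}
\newcommand{\bb}{\bm{\beta}}
\DeclareMathOperator{\HFK}{HFK}
\DeclareMathOperator{\CF}{CF}
\DeclareMathOperator{\SFH}{SFH}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rank}{rank}

\title{The next-to-top term of knot Floer homology via twisted coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
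\keywords{Knot Floer homology}
\subjclass{57K18}

\begin{document}

\begin{abstract}
Binns and Wan proved that, for non-trivial knots with $w$-avoiding exterior, the next-to-top term of knot Floer homology contains a shifted copy of the top term. We give a short proof of their theorem, based on counting one bigon with twisted coefficients. The proof makes no use of the hypothesis on the exterior, so it establishes Sivek's conjecture for all non-trivial null-homologous knots.
\end{abstract}
\maketitle

\section{Introduction}

To a null-homologous knot $K$ in a closed, connected, oriented $3$-manifold $Y$, Ozsv\'ath--Szab\'o~\cite{OSknot} and Rasmussen~\cite{Ras} associate a vector space $\widehat{\HFK}(K,Y)$ over $\F=\Z/2$, equipped with Maslov and Alexander gradings. One would like to know which bigraded vector spaces occur. The following restriction was proposed for knots in $S^3$ in~\cite[Section 1.4]{BVV}, and is stated in this generality in~\cite{BW}.

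\begin{conjecture}[Sivek]\label{con:sivek}
Every null-homologous knot $K\subset Y$ of genus $g\geq1$ satisfies
\[\dim\widehat{\HFK}(K,Y,g-1)\geq\dim\widehat{\HFK}(K,Y,g).\]
\end{conjecture}

Baldwin and Vela-Vick proved this for fibered knots~\cite{BVV}. Ni proved it, with rational coefficients, when $Y$ is a generalized $L$-space with $b_1\leq1$ and the top term lies in a single mod $2$ grading~\cite{Ni}. Recently Zhu proved it for knots in $S^3$ of torsion order one~\cite{Zhu}; his introduction lists the other known cases.

The work closest to ours is that of Binns and Wan~\cite{BW}. They call a knot \emph{$w$-avoiding} if it has an admissible doubly pointed diagram in which no disk of index one covers $w$. They say that $K$ has \emph{$w$-avoiding exterior} if two product annuli decompose the sutured exterior of a minimal genus Seifert surface into a product and the sutured exterior of a $w$-avoiding knot.

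\begin{theorem}[{\cite[Theorem 1.3]{BW}}]\label{thm:BW}
For a non-trivial knot $K\subset Y$ with $w$-avoiding exterior, $\widehat{\HFK}(K,Y,g(K))[-1]$ is a summand of $\widehat{\HFK}(K,Y,g(K)-1)$.
\end{theorem}

The symbol $[-1]$ lowers the Maslov grading by one. The proof in~\cite{BW} involves a case analysis of domains, neck stretching, a surgery exact triangle and a version of the Sarkar--Wang algorithm. We use none of these, and we put no condition on the exterior.

\begin{theorem}\label{thm:main}
Let $S$ be a Seifert surface of genus $g\geq1$ for a knot $K\subset Y$. Then for every Maslov grading $m$,
\[\dim\widehat{\HFK}_{m-1}(K,Y,[S],g-1)\geq\dim\widehat{\HFK}_{m}(K,Y,[S],g).\]
\end{theorem}

Taking $S$ of minimal genus gives Theorem~\ref{thm:BW} and Conjecture~\ref{con:sivek}. Since the top term of a knot in $S^3$ is non-zero~\cite{OSgenus}, it also follows that the next-to-top term of every non-trivial knot in $S^3$ is non-zero, as Baldwin and Vela-Vick asked.

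The idea is as follows. Counting disks that cross one of the two basepoints gives maps $\partial_z$ from the top term to the next-to-top term, and $\partial_w$ back again, with $\partial_w\partial_z=0$. So it suffices to show that $\dim\ker\partial_z\leq\rank\partial_w$. We prove this with coefficients twisted along a curve in $S$, studying $\partial_z$ in one Heegaard diagram and $\partial_w$ in another. After erasing most of the curves, both diagrams reduce to the same small complex, in which the twisting affects a single bigon. Comparing two values of the twisting parameter then carries the kernel of $\partial_z$ into the image of $\partial_w$.

The comparison of $\ker\partial_z$ with the image of $\partial_w$ comes from Ni~\cite[Section 4]{Ni}. Up to orientations and some finger moves, each of our diagrams is of the kind used in~\cite{BVV} for fibered knots and in~\cite{BW} in general. These go back to Honda, Kazez and Mati\'c~\cite{HKM}, as does Lemma~\ref{lem:domains}(1). The generators in Section~\ref{sec:top} correspond to the ``contact class like'' generators of~\cite{BW}. The new step is to use two diagrams and two twisting parameters at once.

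Section~\ref{sec:background} collects the facts we need about Floer homology, and Section~\ref{sec:diagrams} constructs the diagrams. Section~\ref{sec:top} describes the top Alexander grading, and Section~\ref{sec:next} proves Theorem~\ref{thm:main}.

\section{Background}\label{sec:background}

From now on $Y$, $S$, $K=\partial S$ and $g\geq1$ are fixed. We count holomorphic curves in Lipshitz's cylindrical setting~\cite{Lip}, and identify their homology classes with domains.

\subsection{Knot Floer homology}
Let $\cH=(\Sigma,\ba,\bb,w,z)$ be an admissible diagram for $K$. For a basepoint $o$, let $\widehat{\CF}(\cH,o)$ be the complex that counts curves with $n_o=0$. The surface $S$ determines an Alexander grading $A$, and each basepoint $o$ determines a grading $\gr_o$. A domain $D$ from $\x$ to $\y$ satisfies
\begin{equation}\label{eq:gradings}
A(\x)-A(\y)=n_z(D)-n_w(D),\qquad \gr_o(\x)=\gr_o(\y)+\mu(D)-2n_o(D).
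\end{equation}
The Maslov grading is $\gr_w$. In torsion $\mathrm{spin}^c$ structures $\gr_o$ is the usual $\Q$-grading. To cover all $\mathrm{spin}^c$ structures we use its refinement by Gripp and Huang~\cite[Theorem 1.1]{GH}. This takes values in the $\Z$-set of homotopy classes of plane fields on $Y$, lifts the relative cyclic grading, and is invariant under Heegaard moves. A generator that persists through an isotopy missing $o$ keeps its grading.

\begin{lemma}\label{lem:wz}
If $A(\x)=g$, then $\gr_w(\x)=\gr_z(\x)+2g$.
\end{lemma}

\begin{proof}
In torsion $\mathrm{spin}^c$ structures this is the standard identity $\gr_w-\gr_z=2A$; see, for example, \cite[Section 2]{HL}. The general case reduces to this one.

By the construction in~\cite[Section 2.1]{GH}, the two gradings are represented by vector fields $v_w,v_z$ that agree outside a tubular neighborhood $\nu(K)$. On $\nu(K)$ they are given by a rotationally symmetric model that does not depend on the knot. Enlarge $\nu(K)$ to a regular neighborhood $W$ of $S$. Since $[K]=0$ in $H_1(W)$, there is an integer $n$ such that $v_w$ is homotopic in $W$, rel $\partial W$, to the shift $v_z+n$. The common restriction of the fields to $S\setminus\nu(K)$ is determined, up to homotopy rel boundary, by its relative Euler number, hence by $A(\x)$. So the same $n$ works for a generator of Alexander grading $g$ of a genus $g$ knot in $S^3$, and $n=2g$.
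\end{proof}

\subsection{Twisted coefficients}
Let $\K=\F(t,u)$, where $t$ and $u$ are independent variables. Mark a point $p$ on an oriented $\alpha$-curve, away from $\bb$, and let $e(D)$ be the multiplicity of $\partial D$ at $p$. For $\tau\in\{1,t,u\}$, we work over $\K$ and count each curve with weight $\tau^{e(D)}$. This is the theory with twisted coefficients~\cite[Section 8]{OSprop}, for the class of a closed curve on $\Sigma$ that crosses $\ba$ only at $p$.

Let $\partial_0,\partial_w,\partial_z,\partial_{wz}$ be the weighted counts of index one curves with $(n_w,n_z)=(0,0)$, $(1,0)$, $(0,1)$, $(1,1)$ respectively. Write $H^\tau_m(\cH,a)$ for the homology of $\partial_0$ in Maslov grading $m$ and Alexander grading $a$. Thus $H^1=\widehat{\HFK}\otimes\K$, and there are induced maps
\begin{equation}\label{eq:three}
H^\tau_m(\cH,g)\xrightarrow{\ \partial_z\ }H^\tau_{m-1}(\cH,g-1)\xrightarrow{\ \partial_w\ }H^\tau_m(\cH,g).
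\end{equation}
We use four standard facts.

\begin{enumerate}
\item[(T1)] If no generator has $A>g$, the composition in~\eqref{eq:three} is zero. Indeed, $\partial^2=0$ in the full knot complex gives $\partial_w\partial_z+\partial_z\partial_w=\partial_0\partial_{wz}+\partial_{wz}\partial_0$, and $\partial_w$ vanishes on Alexander grading $g$.
\item[(T2)] $\dim H^t_m(\cH,a)\leq\dim H^1_m(\cH,a)$, because setting $t=1$ cannot increase the rank of a matrix over $\F[t^{\pm1}]$.
\item[(T3)] All dimensions and ranks are the same for $\tau=t$ and $\tau=u$.
\item[(T4)] The graded, filtered homotopy type of the twisted complex $\widehat{\CF}(\cH,w)$ is unchanged by isotopies and handleslides of $\bb$ that miss the basepoints. Hence so are the groups and the rank of $\partial_z$ in~\eqref{eq:three}. The equivalences are those of~\cite[Theorem 3.1]{OSknot}, with each curve weighted by $\tau^{e}$.
\end{enumerate}

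\subsection{Sutured Floer homology}
Let $Y(S)$ be the sutured exterior of $S$. Fix an admissible diagram $(\Sigma_M,\ba_M,\bb_M)$ for it~\cite{Juh06}, and let $C_M$ be its untwisted chain complex over $\K$. Juh\'asz~\cite[Theorem 1.5]{Juh08} proved that $\SFH(Y(S))\cong\widehat{\HFK}(K,Y,[S],g)$. We need only the equality of total dimensions
\begin{equation}\label{eq:juhasz}
\dim H_*(C_M)=\dim\widehat{\HFK}(K,Y,[S],g).
\end{equation}

\section{Heegaard diagrams adapted to a Seifert surface}\label{sec:diagrams}

We build a diagram $\cH_0$ for $Y$, and from it two diagrams $\cH_+$ and $\cH_-$ for $K$.

\subsection{A diagram for the $3$-manifold}
Place $\Sigma_M$ in $Y$ with boundary $K$ and interior disjoint from $S$. Then $\Sigma=S\cup\Sigma_M$ is a Heegaard surface. Each side of it is $S\times I$ with $1$-handles attached, whose belt circles are $\ba_M$ on one side and $\bb_M$ on the other.

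Choose disjoint arcs $\overline a_1,\dots,\overline a_{2g}$ that cut $S$ into a disk. The disks $\overline a_i\times I$ on the two sides, taken to miss the $1$-handles, have boundaries $\alpha_i$ and $\beta_i$. Adding these curves to $\ba_M$ and $\bb_M$ gives complete sets of attaching circles $\ba$ and $\bb$. We always write $a_i=\alpha_i\cap\Sigma_M$ and $b_i=\beta_i\cap\Sigma_M$.

Pick a point $o\in K$ and a small disk $\Delta\subset\Sigma$ about it, missing all the curves. Cutting $\Sigma_M$ along $\ba_M$ and the $a_i$ leaves a disk with holes. It therefore contains disjoint paths from both sides of every $a_i$ to $\partial\Delta$. Push a finger of $a_i$ along each path, slightly into $\Delta$. Do the same for the $b_i$, using other points of $\partial\Delta$. These finger moves, of the kind commonly used to achieve admissibility, arrange that
\begin{equation}\label{eq:F}
\text{the region containing $o$ is adjacent to each $a_i$ and each $b_i$ from both sides.}\tag{F}
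\end{equation}

Finally, perturb $\beta_i$ so that in $S$ it runs close to $\overline a_i$ and crosses it exactly twice. The crossings are the corners of a bigon $B_i$, and we name them so that $B_i$ goes from $c_i^+$ to $c_i^-$; see Figure~\ref{fig}. This defines $\cH_0=(\Sigma,\ba,\bb,o)$.

At each $c_i^\pm$, two opposite quadrants lie between $\alpha_i$ and $\beta_i$, and we call them \emph{thin}. The other two belong to the region containing $o$, because the $\overline a_i$ cut $S$ into a disk. Put the marked point $p$ on the $\alpha$-edge of $B_1$, and orient $\alpha_1$ so that $e(B_1)=1$. We use one generic almost complex structure for all diagrams on $\Sigma$, split near the $B_i$.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.95,font=\small]
\fill[gray!25] (1.5,0) .. controls (2,-0.55) and (3,-0.55) .. (3.5,0) -- cycle;
\draw[red,thick] (0,0)--(5,0);
\draw[blue,thick] (0,0.4) .. controls (0.9,0.4) and (1.2,0.33) .. (1.5,0) .. controls (2,-0.55) and (3,-0.55) .. (3.5,0) .. controls (3.8,0.33) and (4.1,0.4) .. (5,0.4);
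\draw[dotted,thick] (0,-1.2)--(0,1.2) node[above]{$K$};
\draw[dotted,thick] (5,-1.2)--(5,1.2) node[above]{$K$};
\fill (1.5,0) circle (2pt) node[below left]{$c_1^+$};
\fill (3.5,0) circle (2pt) node[below right]{$c_1^-$};
\fill (2.5,0) circle (1.5pt) node[above]{$p$};
\node at (2.5,-0.75) {$B_1$};
\node[red] at (4.65,-0.3) {$\alpha_1$};
\node[blue] at (4.65,0.7) {$\beta_1$};
\begin{scope}[shift={(6.5,0.8)}]
\draw[dotted,thick] (0,0)--(7.2,0) node[right]{$K$};
\foreach \k in {1,2,3,4}{
\draw[red,thick] (\k,-2)--(\k,0.4);
\draw[blue,thick,rounded corners=3pt] (\k+0.3,-2)--(\k+0.3,-0.4*\k)--(4.8+0.45*\k,-0.4*\k)--(4.8+0.45*\k,0.4);
\node[below] at (\k+0.15,-2) {$\k$};}
\fill (0.4,0) circle (2pt) node[above]{$o$};
\fill (4.6,0) circle (2pt) node[above]{$q$};
\node at (0.3,-1.4) {$S$};
\end{scope}
\end{tikzpicture}
\caption{Left: $\cH_0$ near $\overline a_1$. The areas above and below the two curves belong to the region containing $o$. Right: a collar of $K$ in $S$ after Step 2, for $g=1$. The $\alpha$-ends are straight and the $\beta$-ends are bent.}\label{fig}
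\end{figure}

\subsection{Two diagrams for the knot}\label{subsec:two}
Fix a sign $\pm$. We isotope the $\beta_i$ in two steps, which do not disturb~\eqref{eq:F}, $p$, or the description of the quadrants at $c_i^\pm$.

\emph{Step 1.} Slide each crossing $c_i^\mp$ along $\overline a_i$, away from $c_i^\pm$, until it has just left $S$; we will not refer to it again in this diagram. Now $\beta_i\cap S$ crosses $\overline a_i$ only at $c_i^\pm$. Its two endpoints are therefore displaced from those of $\overline a_i$ in the same direction along $K$. This direction is determined by whether the thin quadrants are initial or terminal corners. So it is the same for all $i$, and opposite for the two signs. Starting at $o$ and moving in this direction, number the ends of the arcs $\overline a_i$ from $1$ to $4g$. Give each end of $\beta_i\cap S$ the number of the adjacent $\alpha$-end.

\emph{Step 2.} In a thin collar of $K$, away from $\Delta$, drag the points of $\bb\cap K$ in this direction until they have passed all of $\ba\cap K$. The new intersection points in $S$ are the crossings of the $k$th $\beta$-end with the $l$th $\alpha$-end, one for each $k<l$. Put a basepoint $q\in K$ after the last point of $\ba\cap K$ and before the first point of $\bb\cap K$.

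The points $o$ and $q$ divide $K$ into an arc that misses $\bb$ and an arc that misses $\ba$. We thus have a doubly pointed diagram $\cH_\pm$ for $K$, where we set
\[(w,z)=(o,q)\ \text{ in }\cH_+,\qquad (w,z)=(q,o)\ \text{ in }\cH_-.\]
With these labels the two diagrams orient $K$ in the same way. Exchanging the names of the handlebodies at the outset reverses this orientation, so we may assume that it is the orientation of $\partial S$.

The diagrams $\cH_+$ and $\cH_-$ have the same $\Sigma$, $\ba$ and $p$. An isotopy along $K$, supported away from $\ba$, matches their basepoints. Their $\beta$-curves then bound complete disk systems in the same handlebody, disjoint from the same trivial arc. They therefore differ by isotopies and handleslides missing the basepoints, and (T4) applies.

\subsection{Domains and admissibility}
Let $D$ be a domain from $\x$ to $\y$ with $n_o(D)=0$. Write $[c\in\x]$ for $1$ if $c\in\x$ and $0$ otherwise. The corner condition at $c_i^\pm$ reads
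\begin{equation}\label{eq:corner}
\text{sum of the two thin multiplicities of $D$ at $c_i^\pm$}=\pm\big([c_i^\pm\in\x]-[c_i^\pm\in\y]\big).
\end{equation}

\begin{lemma}\label{lem:domains}
Let $D\geq0$ be a domain from $\x$ to $\y$ in $\cH_0$, $\cH_+$ or $\cH_-$, with $n_o(D)=0$.
\begin{enumerate}
\item Suppose that $c=c_i^-\in\x$ or $c=c_i^+\in\y$. Then $c\in\x\cap\y$ and $D$ vanishes near $c$. The holomorphic representatives of $D$ consist of the constant strip at $c$ together with a representative of $D$ in the diagram with $\alpha_i$ and $\beta_i$ erased.
\item If neither $\x$ nor $\y$ has a point on $a_i$, then $\partial D$ has multiplicity zero along $a_i$. The same holds for $b_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the left side of~\eqref{eq:corner} is non-negative and the right side is non-positive, so both vanish. The component of a holomorphic curve asymptotic to $c$ covers no quadrant at $c$, and so it is the constant strip. It accounts for all of the curve's boundary on $\alpha_i$ and $\beta_i$.

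In (2), $\partial D$ has a constant multiplicity $k$ along $a_i$. By~\eqref{eq:F}, both $k$ and $-k$ occur as multiplicities of $D$. Hence $k=0$.
\end{proof}

The proof of (2) also shows that a non-negative periodic domain with $n_o=0$ has no boundary on any $\alpha_i$ or $\beta_i$. It is then a periodic domain of $(\Sigma_M,\ba_M,\bb_M)$, and so it is zero. Thus all three diagrams are admissible, as are the diagrams obtained from them by erasing pairs $\alpha_i,\beta_i$. Since $K$ is null-homologous, $n_q=n_o$ on periodic domains, and $\cH_\pm$ is admissible for either basepoint.

\subsection{Gradings}
Put $\bm c^\pm=\{c_1^\pm,\dots,c_{2g}^\pm\}$.

\begin{lemma}\label{lem:gradings}
\begin{enumerate}
\item Every generator $\x$ of $\cH_\pm$ has $A(\x)=|\x\cap S|-g$. In particular, $A(\x)\leq g$.
\item For each generator $\x$ of $C_M$, the Maslov grading of $\bm c^+\cup\x$ in $\cH_+$ equals that of $\bm c^-\cup\x$ in $\cH_-$.
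\end{enumerate}
\end{lemma}

\begin{proof}
(1) The subsurface $S\subset\Sigma$ is a relative periodic domain with $w$ and $z$ on its boundary. The first Chern class formula~\cite[Proposition 1.3]{HL} therefore gives $2A(\x)=\chi(S)+2|\x\cap S|-1$, up to an overall sign, which is fixed by~\eqref{eq:gradings}.

To find the sign, take a domain $D$ from $\x$ to $\y$, and walk along $K$ from $o$ to $q$ in the direction of Step 2. We cross each $\alpha_i$ twice, each time towards the side of the corresponding thin quadrant. The two jumps of $D$ add up to $\pm(|\x\cap\overline a_i|-|\y\cap\overline a_i|)$, with the sign of~\eqref{eq:corner}. Summing over $i$ gives $n_z(D)-n_w(D)=|\x\cap S|-|\y\cap S|$ in both diagrams, as required. Only $2g$ of the $\alpha$-curves meet $S$, so $A\leq g$.

(2) In $\cH_0$ the domain $B_1+\dots+B_{2g}$ shows that $\gr_o(\bm c^+\cup\x)=\gr_o(\bm c^-\cup\x)+2g$. These gradings persist in $\cH_+$ and $\cH_-$ respectively. Since $o=w$ in $\cH_+$ and $o=z$ in $\cH_-$, the claim follows from Lemma~\ref{lem:wz}.
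\end{proof}

We grade $C_M$ by this common Maslov grading.

\section{Generators of maximal Alexander grading}\label{sec:top}

Let $C_\pm$ be the part of the knot Floer complex of $\cH_\pm$ in Alexander grading $g$, with the differential $\partial_0$.

\begin{proposition}\label{prop:top}
For each $\tau\in\{1,t,u\}$, the map $\x\mapsto\bm c^\pm\cup\x$ identifies $C_M$ with a direct summand of the complex $C_\pm$, and the other generators span an acyclic complement. In particular, $H^\tau_m(\cH_\pm,g)\cong H_m(C_M)$.
\end{proposition}

\begin{proof}
Let $D\geq0$ be a domain with $n_w=n_z=0$ that joins $\bm c^\pm\cup\x$ to a generator $\y$ of $C_\pm$, in either direction. Both generators have $2g$ points in $S$, and hence no point on any $a_i$ or $b_i$. By Lemma~\ref{lem:domains}(2), $\partial D$ does not cross $K$, so $D$ vanishes along $K$. Let $D_S$ be the part of $D$ in $S$.

Let $I$ be the set of $i$ with $c_i^\pm\notin\y$. For $i\in I$, the point of $\y$ on $\alpha_i$ lies on some $\alpha$-end $l_i$, and the point of $\y$ on $\beta_i$ lies on some $\beta$-end $k_i$. Consider the path that runs in $S$ from the first point along $\alpha_i$ to $c_i^\pm$, and then along $\beta_i$ to the second. Up to sign, $\partial D_S$ is the sum of these paths over $i\in I$.

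Relative to the collar of $K$, the $i$th path is null-homologous if $k_i=l_i$, and is homologous to $\pm\overline a_i$ otherwise. Since $\partial D_S$ is null-homologous and the $\overline a_i$ are independent in $H_1(S,K)$, we have $k_i=l_i$ for every $i\in I$. But at each point of $\y\cap S$ outside $\bm c^\pm$, the $\beta$-end has a smaller number than the $\alpha$-end. Thus $\sum k_i<\sum l_i$ unless $I$ is empty. It follows that $I=\emptyset$ and $D_S=0$.

So $\y$ contains $\bm c^\pm$, and $D$ is a domain of $(\Sigma_M,\ba_M,\bb_M)$ with $e(D)=0$. By Lemma~\ref{lem:domains}(1) it is counted exactly as in $C_M$. This gives the direct sum decomposition. By (T2), (T3) and~\eqref{eq:juhasz}, $\dim H_*(C_\pm)\leq\dim H_*(C_M)$, so the complement is acyclic.
\end{proof}

\section{The next-to-top Alexander grading}\label{sec:next}

\subsection{The complex of a single arc}
Erase $\alpha_i$ and $\beta_i$ for all $i\geq2$, and remove a small disk about $o$. This turns $\cH_0$, $\cH_+$ and $\cH_-$ into admissible sutured diagrams. Call their chain groups $N_0$, $N_+$ and $N_-$, and write $d^\tau$ for the twisted differentials.

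By Lemma~\ref{lem:domains}(1), appending $c_2^\pm,\dots,c_{2g}^\pm$ to each generator identifies
\begin{equation}\label{eq:subquot}
N_-\text{ with a subcomplex of }\widehat{\CF}(\cH_-,z),\qquad N_+\text{ with a quotient complex of }\widehat{\CF}(\cH_+,w).
\end{equation}
In both cases the generators have Alexander grading $g$ or $g-1$, by Lemma~\ref{lem:gradings}.

For $N=N_0$ or $N_-$, define $\iota\colon C_M\to N$ by $\iota(\x)=\{c_1^-\}\cup\x$. For $N=N_0$ or $N_+$, define $\pi\colon N\to C_M$ by $\pi(\{c_1^+\}\cup\x)=\x$, with all other generators sent to zero. By Lemma~\ref{lem:domains}(1) again, these are chain maps for every $\tau$.

\begin{lemma}\label{lem:bigon}
On $N_0$ we have $d^t+d^u=(t+u)\,\iota\circ\pi$.
\end{lemma}

\begin{proof}
Only domains with $e(D)\neq0$ contribute to $d^t+d^u$. One side of $p$ lies in the region containing $o$, so $e(D)$ is the multiplicity of $D$ in $B_1$. Suppose that $D\geq0$ and that this multiplicity is positive.

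Apply~\eqref{eq:corner} at $c_1^+$ and at $c_1^-$. It shows that $e(D)=1$, that $D$ goes from some $\{c_1^+\}\cup\x$ to some $\{c_1^-\}\cup\y$, and that $D$ vanishes on the two thin quadrants outside $B_1$. Hence $D$ is the disjoint union of $B_1$ and a domain $D'$ from $\x$ to $\y$ in $(\Sigma_M,\ba_M,\bb_M)$.

If $\mu(D)=1$ then $\mu(D')=0$, so $D$ has a holomorphic representative only when $D'=0$. The bigon itself has exactly one, up to translation. It contributes $\tau\,\iota\circ\pi$ to $d^\tau$.
\end{proof}

\begin{lemma}\label{lem:zero}
The composition $H_*(N_+,d^t)\xrightarrow{\pi_*}H_*(C_M)\xrightarrow{\iota_*}H_*(N_-,d^u)$ is zero.
\end{lemma}

\begin{proof}
The isotopies of $\beta_1$ in Section~\ref{subsec:two} induce continuation maps
\[\Phi_+\colon(N_+,d^t)\to(N_0,d^t),\qquad \Phi_-\colon(N_0,d^u)\to(N_-,d^u),\]
defined as in~\cite[Section 9]{Lip} with the weights $\tau^e$. The isotopy defining $\Phi_\pm$ is stationary near $c_1^\pm$, and it misses paths from the two quadrants that are not thin to $o$. So the proof of Lemma~\ref{lem:domains}(1) applies to the curves counted by $\Phi_\pm$.

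Thus a curve counted by $\pi\circ\Phi_+$ or by $\Phi_-\circ\iota$ consists of the constant strip at $c_1^\pm$ and a curve with boundary on $\ba_M\cup\bb_M$. The latter curves have weight one, and they define the continuation map of $C_M$ for the constant isotopy, which induces the identity. Hence $\pi\circ\Phi_+=\pi$ and $\Phi_-\circ\iota=\iota$ on homology.

It therefore suffices to prove the lemma with $N_0$ in place of both $N_+$ and $N_-$. If $n\in N_0$ and $d^tn=0$, then Lemma~\ref{lem:bigon} gives $\iota\pi(n)=d^u\big(n/(t+u)\big)$.
\end{proof}

\subsection{The rank inequality}

\begin{proposition}\label{prop:rank}
For every Maslov grading $m$,
\[\dim\ker\big(\partial_z|_{H^t_m(\cH_+,g)}\big)\leq\rank\big(\partial_w\colon H^u_{m-1}(\cH_-,g-1)\to H^u_m(\cH_-,g)\big).\]
\end{proposition}

\begin{proof}
Proposition~\ref{prop:top} gives isomorphisms $H^t_m(\cH_+,g)\cong H_m(C_M)\cong H^u_m(\cH_-,g)$. We show that their composition sends the kernel of $\partial_z$ into the image of $\partial_w$.

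Let $\xi\in C_+$ represent a class in the kernel, and let $v\in C_M$ be its projection. Then $\partial_0\xi=0$, and $\partial_z\xi=\partial_0\xi'$ for some $\xi'$ of Alexander grading $g-1$. The boundary of $\xi+\xi'$ in $\widehat{\CF}(\cH_+,w)$ is therefore supported in Alexander gradings at most $g-2$. By~\eqref{eq:subquot}, $\xi+\xi'$ projects to a $d^t$-cycle $n\in N_+$, and $\pi(n)=v$.

By Lemma~\ref{lem:zero}, $\iota(v)=d^u\eta$ for some $\eta\in N_-$. Using~\eqref{eq:subquot}, regard $\eta$ as a chain in $\widehat{\CF}(\cH_-,z)$, and split it by Alexander grading as $\eta_{g-1}+\eta_g$. The two components of the equation $d^u\eta=\iota(v)$ are
\[\partial_0\eta_{g-1}=0,\qquad \partial_w\eta_{g-1}+\partial_0\eta_g=\bm c^-\cup v.\]
So the class of $\bm c^-\cup v$ equals $\partial_w[\eta_{g-1}]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By (T3) and (T4), Proposition~\ref{prop:rank} remains true with the diagram $\cH_-$ and the parameter $t$ on both sides. For the two maps in~\eqref{eq:three}, it then says that $\rank\partial_z+\rank\partial_w\geq\dim H^t_m(\cH_-,g)$. Consequently
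\begin{align*}
\dim\widehat{\HFK}_{m-1}(K,Y,[S],g-1)&\geq\dim H^t_{m-1}(\cH_-,g-1)&&\text{by (T2)}\\
&\geq\rank\partial_z+\rank\partial_w&&\text{by (T1)}\\
&\geq\dim H^t_m(\cH_-,g)\\
&=\dim\widehat{\HFK}_m(K,Y,[S],g),
\end{align*}
where the last equality is Proposition~\ref{prop:top} for $\tau=t$ and $\tau=1$.
\end{proof}

\begin{remark}
The twisting cannot be dropped from Proposition~\ref{prop:rank}. For the fibered knot with identity monodromy, the untwisted maps $\partial_z$ and $\partial_w$ both vanish~\cite[Section 9]{OSknot}, while the top term has dimension one.
\end{remark}

\end{document}
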